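\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\CcI}{C_c^\infty}
\newcommand{\pp}{\mathrm{pp}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{sp}
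\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ang}{\langle}{\rangle}

\title[Asymptotic completeness for $\phi^4_2$]{The $\phi^4$ field on two-dimensional Minkowski space: asymptotic completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove asymptotic completeness, at all energies, for the $\phi^4$ quantum field theory in two spacetime dimensions, for all couplings at which the symmetric theory has a unique vacuum and a mass gap. The proof is based on cutoffs to the radial set of the many-particle flow, which are built from the local distribution of energy and momentum.

The argument applies to any massive two-dimensional scalar theory with linear energy bounds in which states of bounded energy are controlled by finitely many wave functions. We verify this condition for $\phi^4_2$ by stochastic localization of the Euclidean measure.
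\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\phi$ be the Hermitian scalar quantum field on $\RR^{1+1}$ with bare mass $m_0>0$ and interaction
\[
  \lambda\,{:}\phi^4{:}+\lambda'\,{:}\phi^2{:}\,,\qquad \lambda>0,\quad \lambda'\in\RR,
\]
constructed as the infinite volume limit with half-Dirichlet boundary conditions \cite{GRS,Simon}. We denote its Hilbert space, vacuum, energy and momentum by $\cH$, $\Omega$, $H$ and $P$, and set $M=(H^2-P^2)^{1/2}$. A theory is called \emph{massive} if $0$ is a simple isolated eigenvalue of $H$. In this paper we show that every state of the massive $\phi^4_2$ theory is a scattering state.

The one-particle space is the closed span of the eigenvectors of $M$ in $\Omega^\perp$. The corresponding eigenvalues are the \emph{masses}, and $\cF$ is the symmetric Fock space over the one-particle space. Suppose that $B_1,\dots,B_n$ are almost local operators and that $B_i^*\Omega$ has mass $\mu_i$. For $f_i\in\CcI(\RR)$, consider
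\begin{equation}\label{eq:HR}
  \Psi_t=\prod_{i=1}^n\Big(\int f_{i,t}(x)B_i(x)^*\,dx\Big)\Omega,\qquad
  f_{i,t}(x)=\frac1{2\pi}\int e^{ipx-it\sqrt{p^2+\mu_i^2}}f_i(p)\,dp.
\end{equation}
If the wave packets have disjoint sets of velocities, then $e^{itH}\Psi_t$ converges as $t\to\pm\infty$ by the Haag--Ruelle theorem \cite{Haag,Ruelle,Hepp}. The limits define isometries $V^\pm$, the wave operators. When a mass is not isolated in the spectrum, $B_i^*\Omega$ can in general only be made close to an eigenvector. A second limit is then needed (Section~\ref{sec:HR}), and its existence is part of what we prove.

Our main results are Theorem~\ref{thm:complete}, which derives asymptotic completeness from a condition at fixed time, and Theorem~\ref{thm:frame}, which verifies this condition for $\phi^4_2$. Together they give the following.

\begin{theorem}\label{thm:main}
If the $\phi^4_2$ theory is massive, then the wave operators
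\[
  V^\pm\colon\cF\longrightarrow\cH
\]
exist and are unitary. In particular, the scattering operator $(V^+)^*V^-$ is unitary.
\end{theorem}

The hypothesis holds at weak coupling \cite{GJS}, but no smallness is used. The theorem covers \textbf{all energies} and makes no assumption on \textbf{bound states}. It does not cover the critical point, the two-phase region, or interactions of higher degree.

The proof is guided by the free flow. A particle with energy-momentum $p=(p^0,p^1)$ and velocity $u=p^1/p^0$ has a rescaled position $y=x/t$ which satisfies $t\,dy/dt=u-y$. The fixed points of the many-particle flow form the \emph{radial set}, on which $y_i=u_i$ for all $i$. The function
\begin{equation}\label{eq:Phi-intro}
  \Phi=\sum_i\frac{p_i^0-y_ip_i^1}{\sqrt{1-y_i^2}}
\end{equation}
decreases strictly along the flow off the radial set. It is linear in the momenta, so it is unchanged by collisions, including those which create particles. On the radial set it is the sum of the masses, and so it takes only countably many values there.

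Over the collisions, however, the dynamics is operator valued, and a general function of the individual momenta has no useful quantization. Baskin, Doll and Gell-Redman \cite{BDGR} meet an obstacle of the same kind in constructing the Feynman propagator for asymptotically static potentials. They replace variable order weights by fixed cutoffs to parts of the radial set, and build these cutoffs from functions of the limiting Hamiltonians. Our cutoffs are similar in spirit, and are functions of integrals of the energy and momentum densities. Because of the gaps in the values of $\Phi$, their derivatives can be placed where the flow is strictly monotone. The resulting estimates split a state into two states of lower energy, and we conclude by induction.

\subsection{Related work}

The problem of deciding when a field theory has a complete particle interpretation goes back to Ruelle \cite{Ruelle} and Haag--Swieca \cite{HS}. For weakly coupled $P(\phi)_2$ models, completeness is known in the two-particle region by Spencer--Zirilli \cite{SZ}, and in the three-particle region by Combescure--Dunlop \cite{CD}. Completeness at all energies is known for models with factorizing $S$-matrices \cite{Lechner,Tanimoto}, which are constructed from their scattering data and have no particle production. Dybalski--G\'erard \cite{DG} gave a general criterion in terms of asymptotic observables, and left open whether it can be checked in interacting models. See \cite{HPR} for a recent account. To our knowledge, Theorem~\ref{thm:main} is the first completeness result at all energies for an interacting $P(\phi)_2$ model.

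Several ideas below are taken from earlier work. The cutoffs of \cite{BDGR}, which ours resemble, descend from G\'erard--Isozaki--Skibsted \cite{GIS} and Vasy \cite{Vasy}. Channel cutoffs whose derivatives avoid the propagation set are due to Sigal--Soffer \cite{SS}, and the operators of Section~\ref{sec:splitting} follow Deift--Simon \cite{DS}. The function \eqref{eq:Phi-intro} is a relativistic analogue of the observables of Enss \cite{Enss} and Graf \cite{Graf}, and we treat thresholds as in Mourre theory \cite{PSS}. Square integrable wave functions of energy decreasing operators come from Buchholz \cite{Buchholz} and \cite{DG}. The limits in Section~\ref{sec:char} are close in spirit to the particle weights of \cite{BPS}, and Lemma~\ref{lem:dual} is a version of a theorem of Jaffard \cite{Jaffard}.

On the Euclidean side we use the stochastic localization of Eldan \cite{Eldan}. We control it, following Bauerschmidt--Dagallier \cite{BD}, by the correlation inequality of Ding--Song--Sun \cite{DSS}. The monotonicity in Proposition~\ref{prop:lattice} adapts that of Klartag--Putterman \cite{KP}. The use of Appell polynomials with a Poincar\'e inequality is also borrowed from the study of log-concave measures.

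\subsection*{Outline of the paper}
Section~\ref{sec:wave} introduces the frame condition and uses it to construct densities of energy and momentum. Section~\ref{sec:calculus} develops a calculus for these densities and identifies its characteristic set. Section~\ref{sec:localizers} contains the localizers and the propagation estimates, from which we obtain the wave operators and their completeness in Section~\ref{sec:construction}. The frame condition for $\phi^4_2$ is proved in Section~\ref{sec:phi4}.

\section{Wave functions}\label{sec:wave}

In Sections~\ref{sec:wave}--\ref{sec:construction} we consider a massive Wightman theory of finitely many Hermitian scalar fields on $\RR^{1+1}$, in units such that $M\ge1$ on $\Omega^\perp$. We assume \emph{linear energy bounds}: for each field $\phi$ and each $k$, the norm of $(1+H)^k\phi(h)(1+H)^{-k-1}$ is bounded by a Schwartz seminorm of $h$. We write $(P^0,P^1)=(H,P)$ and $\cH_E=\Ran 1_{[0,E]}(H)$.

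\subsection{Letters and words}

Let $\cP$ be the algebra of finite sums of operators
\[
  \int h(z_1,\dots,z_n)\phi(z_1)\cdots\phi(z_n)\,dz,\qquad h\in\mathcal S(\RR^{2n}),
\]
acting on the smooth vectors of $H$. A subset of $\cP$ is \emph{bounded} if its elements can be written with $n$ bounded and $h$ in a bounded set. Convergence and rapid decay in $\cP$ are understood in the same way. We write $A(z)$ for the translate of $A$ by $z\in\RR^2$, and $A(x)=e^{-ixP}Ae^{ixP}$ for $x\in\RR$. By locality, $[A,B(z)]$ decays rapidly in $\cP$ in each cone $\abs{z^1}\ge c\abs{z^0}$ with $c>1$, uniformly for $A,B$ in a bounded set.

Set $\delta^\nu A=[A,P^\nu]$. Smooth functions $\theta(\delta)$ act on $\cP$ as Fourier multipliers, and $\spec A\subset\RR^2$ denotes the spectrum of $A$ with respect to $\delta$. This is the set of energy-momenta which $A$ removes. Since $H$ has no eigenvalue other than $0$, the space $\cP\Omega\cap\cH_E$ is dense in $\cH_E$. We use the cluster theorem in the following form.

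\begin{lemma}[\cite{AHR,Ruelle}]\label{lem:cluster}
Let $A$ and $A'$ be products of a bounded number of translates of elements of a bounded subset of $\cP$. Assume that the translation vectors satisfy $\abs{z^0}\le\rho/4$, with $z^1\le x_0-\rho$ for $A$ and $z^1\ge x_0+\rho$ for $A'$. Then
\[
  \ang{\Omega,AA'\Omega}=\ang{\Omega,A\Omega}\ang{\Omega,A'\Omega}+O(\rho^{-\infty}).
\]
\end{lemma}

\begin{definition}
A \emph{letter} is an operator $B\in\cP$ with $B\Omega=0$. It is \emph{strict} if $\spec B$ is a compact subset of $\{p^0\ge1/2\}$. A \emph{word} is a finite sequence $w=(B_1,\dots,B_n)$ of letters, $n\ge0$, and it is strict if its letters are. For $x\in\RR^n$ we set
\[
  b_w(x)=B_1(x_1)\cdots B_n(x_n),\qquad e_w(x)=b_w(x)^*\Omega,\qquad (W_w\psi)(x)=\ang{e_w(x),\psi}.
\]
\end{definition}

For $x\in\RR^n$ and $y\in\RR^{n'}$, let $d(x,y)$ be the Hausdorff distance between the sets $\{x_i\}$ and $\{y_j\}$, which is infinite if exactly one of them is empty. A kernel is \emph{local} if it is $O(\ang{d(x,y)}^{-\infty})$. The set $\{y: d(x,y)\le r\}$ has measure at most $(2nr)^{n'}$. Hence local kernels are bounded on $L^2$, by Schur's test, and are closed under composition.

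\begin{lemma}\label{lem:gram}
The following statements hold uniformly for letters in a bounded set.
\begin{enumerate}
\item $\ang{e_w(x),e^{isH}e_{w'}(y)}$ is bounded, and it is $O(\ang{d(x,y)}^{-\infty})$ for $d(x,y)\ge C\abs s$. In particular $W_w\colon\cH\to L^2(\RR^n)$ is bounded, even if the letters depend measurably on $x$.
\item Let $F_\rho$ be the indicator function of $\{\min_{i\neq j}\abs{x_i-x_j}\ge\rho\}$. As $\rho\to\infty$,
\[
  \Big\lVert F_\rho\Big(W_wW_{w'}^*-\sum_\pi\big(\textstyle\bigotimes_i W_{B_i}\big)\pi\big(\bigotimes_i W_{B'_i}\big)^*\Big)F_\rho\Big\rVert\to0.
\]
Here $\pi$ runs over the permutations of the factors of $\cH^{\otimes n}$, and the sum is absent if the lengths differ.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $x_i$ has distance $r$ from the set $\{y_j\}$. Then some subset of the points of $x$ contains $x_i$ and has distance at least $r/n$ from all other points of $x$ and $y$. We commute the corresponding letters to the right, where they annihilate $\Omega$. The errors are $O(r^{-\infty})$, which proves (1).

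In (2), both kernels are local, so it suffices to prove uniform convergence on $\{d(x,y)\le r\}$ for each $r$. For $\rho\gg r$, the points of $x$ and $y$ are matched by a unique bijection, and the matched pairs are far from each other. Lemma~\ref{lem:cluster} then factorizes the kernel.
\end{proof}

\subsection{The frame condition}

For a finite family of words, let $X$ be the disjoint union of their spaces $\RR^n$. We write $b(x)$ and $e(x)$ for $x\in X$, and $W\colon\cH\to L^2(X)$ for the direct sum of the $W_w$.

\begin{definition}\label{def:frame}
The theory satisfies the \emph{frame condition} if for every $E$ there is a finite family of strict words, including the empty word, such that
\[
  \norm\psi\le C_E\norm{W\psi}\quad\text{for all }\psi\in\cH_E.
\]
\end{definition}

We assume this condition until the end of Section~\ref{sec:construction}. It implies that a state can be recovered from its wave functions in a local way.

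\begin{lemma}\label{lem:dual}
For every $E$ there are a finite family of strict words and a Hermitian, translation invariant, local kernel $R$ on $X\times X$ such that $W^*RW=1$ as a form on $\cH_E$.
\end{lemma}

\begin{proof}
Take the family for the energy $E+1$, and multiply $W$ by a constant so that $\norm W\le1$. Let $g\in\CcI((-1,E+1))$ satisfy $0\le g\le1$ and $g=1$ on $[0,E]$, and write $g=g(H)$. The operator $Z=g(1-W^*W)g$ satisfies $0\le Z\le1-c$ for some $c>0$. For $\psi\in\cH_E$ we have $(1-Z)\psi=gW^*W\psi$. Thus the required identity holds with
\[
  R=Wg(1-Z)^{-2}gW^*=\sum_{k\ge0}(k+1)R_k,\qquad R_k=WgZ^kgW^*.
\]
Clearly $\abs{R_k(x,y)}\le C(1-c)^k$.

On the other hand, $R_k$ is a signed sum of $2^k$ products of at most $k+1$ factors $Wg^jW^*$, $j\le 2k+2$. Each factor has norm at most $1$. By Lemma~\ref{lem:gram} and the Fourier transform, its kernel is bounded by $C_Nj^{N'}\ang d^{-N}$. Given $x,y$, we split each kernel at the distance $d(x,y)/(2k+2)$. The product of the near parts vanishes at $(x,y)$, and telescoping gives $\abs{R_k(x,y)}\le C_N5^k\ang{d(x,y)}^{-N}$ for every $N$. The base $5$ does not depend on $N$. A fixed geometric mean of the two bounds is therefore summable in $k$, and shows that $R$ is local.
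\end{proof}

\subsection{Densities of energy and momentum}

Let $q\in\cP$ have compact spectrum, with $q\Omega=q^*\Omega=0$. For a polynomially bounded function $f$, the integral $q[f]=\int f(z)q(z)\,dz$ over $z\in\RR$ converges on $\cP\Omega$. Commuting it to the left gives
\begin{equation}\label{eq:leibniz}
  W_w\,q[f]=\sum_iW_{w_i},\quad\text{where $w_i$ has }\int f(x_i+z)[B_i,q(z)]\,dz\text{ in place of }B_i.
\end{equation}
By Lemma~\ref{lem:gram} and the frame condition, the norm of $q[f]$ on $\cH_E$ is at most $C\norm f_\infty$.

\begin{proposition}\label{prop:density}
For every $E$ there are symmetric $q^0,q^1\in\cP$, with compact spectrum in $\{\abs{p^0}\le1/8\}$, such that $q^\nu\Omega=0$ and $q^\nu[1]=P^\nu$ on $\cH_E$.
\end{proposition}

\begin{proof}
For $E=1/2$ we take $q^\nu=0$. Suppose that $q=q^\nu$ is given for some $E\ge1/2$; we pass to $E+1/4$. The symmetric operator $D=P^\nu-q[1]$ vanishes on $\cH_E$, so its range has energy at least $E$. It commutes with spatial translations, and $[D,\cdot]$ is a derivation of $\cP$. Let $\chi\in\CcI((-1,E+1/2))$ be real and equal to $1$ on $[0,E+3/8]$, and set $K=\chi(H)D\chi(H)$. Then $K=D$ on $\cH_{E+1/4}$.

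Take $W$ and $R$ from Lemma~\ref{lem:dual} for the energy $E+1$. The kernel of $WKW^*$ is local, and we claim that it also decays rapidly in $\diam x$. Split $x$ at its largest gap, and let $A_1,A_2$ be the products of the operators $B_i(x_i)^*$ on the two sides. The Leibniz rule and locality give
\[
  De(x)=A_2DA_1\Omega+A_1DA_2\Omega+O((\diam x)^{-\infty}).
\]
Each $A_j$ raises the energy by at least $1/2$. Hence $\chi(H)$ annihilates both main terms, which proves the claim. It follows that the translation invariant Hermitian kernel $k=RWKW^*R$ decays rapidly in $\diam(x\cup y)$.

Let $\chi_1\in\CcI((E-1/4,E+1))$ be real and equal to $1$ on $[E,E+1/2]$, and set $\tilde b(x)=\chi_1(\delta^0)b(x)$. Then $K=\chi_1(H)W^*kW\chi_1(H)$. Moreover, $\tilde b(y)$ maps $\cH_{E+1/4}$ into $\cH_{1/2}=\CC\Omega$. Therefore
\[
  K=\iint k(x,y)\,\tilde b(x)^*\tilde b(y)\,dx\,dy\quad\text{on }\cH_{E+1/4}.
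\]
Inserting a factor $\rho(x_1)$, with $\rho\in\CcI(\RR)$ real and $\int\rho=1$, defines $q'\in\cP$ with $q'\Omega=q'^*\Omega=0$ and $q'[1]=q'^*[1]=D$ on $\cH_{E+1/4}$. The new density is $\theta(\delta^0)(q+(q'+q'^*)/2)$, where $\theta\in\CcI((-1/8,1/8))$ is real and even with $\theta(0)=1$.
\end{proof}

\section{A calculus for the distribution of energy and momentum}\label{sec:calculus}

We fix $E$ and take the densities of Proposition~\ref{prop:density} for the energy $E+4$. We also fix a real $\gamma\in\CcI((-1,E+3))$ equal to $1$ on $[0,E+5/2]$, and write $\gamma=\gamma(H)$.

\subsection{Basics of the calculus}

A \emph{profile} is a smooth map $f=(f_0,f_1)\colon\RR\to\RR^2$ which is constant near $+\infty$ and near $-\infty$. We write $f\cdot p=f_0p^0+f_1p^1$. With $\dot q=i[H,q]$ and $t\ge1$, we define
\[
  Q_t[f]=\sum_\nu q^\nu[f_\nu(\cdot/t)],\qquad
  J_t[f]=\sum_\nu\dot q^\nu[F_\nu],\quad F_\nu(z)=\int_0^zf_\nu(z'/t)\,dz'.
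\]
Since $\dot q^\nu[1]=0$ on $\cH_{E+4}$, we have $i[H,Q_t[f]]=t^{-1}J_t[f']$ there. Set $\sigma^\nu B=\int z[B,\dot q^\nu(z)]\,dz$. The word obtained by applying $\delta^\nu$ or $\sigma^\nu$ to the $i$th letter of $w$ is denoted by $\delta_i^\nu w$ or $\sigma^\nu_iw$.

\begin{lemma}\label{lem:symbol}
If the letters of $w$ have compact spectrum in $\{p^0\ge0\}$, then on $\cH_{E+4}$
\begin{equation}\label{eq:symbol}
\begin{aligned}
  W_wQ_t[f]&=\sum_{i,\nu}f_\nu(x_i/t)W_{\delta^\nu_iw}+O(t^{-1}),\\
  W_wJ_t[f]&=\sum_{i,\nu}f_\nu(x_i/t)W_{\sigma^\nu_iw}+O(t^{-1}).
\end{aligned}
\end{equation}
The operators $Q_t[f]$ and $J_t[f]$ are uniformly bounded on $\cH_{E+4}$, and on $\cH_{E+3}$
\[
  [Q_t[f],Q_t[g]]=O(t^{-1}),\qquad [J_t[f],Q_t[g]]=[J_t[g_0f],H]+O(t^{-1}).
\]
\end{lemma}

\begin{proof}
Expand $f_\nu((x_i+z)/t)$ and $F_\nu(x_i+z)$ at $z=0$ in \eqref{eq:leibniz}. The letters preserve $\cH_{E+4}$, so $[B_i,q^\nu[1]]=\delta^\nu B_i$ and $[B_i,\dot q^\nu[1]]=0$ there. The remainders are $t^{-1}$ times bounded families of letters. This proves \eqref{eq:symbol}, and the uniform bounds follow from the frame condition.

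For the commutators, we apply \eqref{eq:symbol} twice to a strict word and use the frame condition again. Operations on different letters commute, and so do $\delta^0$ and $\delta^1$. Integration by parts shows that $[\delta^1,\sigma^\nu]B$ is a multiple of $[B,\dot q^\nu[1]]$, which does not contribute. What remains is $\sum (g_0f_\nu)(x_i/t)W_{[\delta^0,\sigma^\nu]_iw}$, and this equals $W_w[J_t[g_0f],H]+O(t^{-1})$.
\end{proof}

Write $\ang Y_L=L^{-1}\int_0^Le^{isH}Ye^{-isH}\,ds$, so that $\norm{[H,\ang Y_L]}\le2\norm Y/L$. During a time $L$, the operator $\gamma Q_t[g]\gamma$ changes by $O(L/t)$. Hence Lemma~\ref{lem:symbol} gives
\begin{equation}\label{eq:avgcomm}
  \norm{[\ang{\gamma J_t[f]\gamma}_L,\gamma Q_t[g]\gamma]}\lesssim L^{-1}+L/t,\qquad L\ge1.
\end{equation}
We choose $L=\sqrt t$ and define
\[
  A_t[f]=\ang{\gamma Q_t[f]\gamma}_{\sqrt t},\qquad S_t[f]=\ang{\gamma(J_t[f']-Q_t[yf'])\gamma}_{\sqrt t},
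\]
where $y$ is the argument of the profile. From now on, $\equiv$ means equality up to $O(t^{-1/2})$ in norm, and $\bD=\partial_t+i[H,\cdot]$. Then
\begin{gather*}
  A_t[f]\equiv\gamma Q_t[f]\gamma,\qquad t\bD A_t[f]\equiv S_t[f],\\
  [A_t[f],A_t[g]]\equiv[A_t[f],S_t[g]]\equiv[H,A_t[f]]\equiv[H,S_t[f]]\equiv0.
\end{gather*}

Given profiles $f^1,\dots,f^k$, a \emph{symbol} is a smooth function $a$ on $\RR^{1+k}$ which vanishes when the first variable is outside a compact subset of $(-1,E+2)$. We cut $a$ off outside a large cube containing the spectra of the $A_t[f^j]$, write $a(\lambda)=\int\hat a(\tau)e^{i\tau\cdot\lambda}\,d\tau$, and set
\[
  \Op(a)=\int\hat a(\tau)\,e^{i\tau_0H}e^{i\tau_1A_t[f^1]}\cdots e^{i\tau_kA_t[f^k]}\,d\tau.
\]
The range of $\Op(a)$ lies in $\cH_{E+2}$. By Duhamel's formula,
\begin{equation}\label{eq:calculus}
\begin{gathered}
  \Op(a)\Op(b)\equiv\Op(ab),\qquad \Op(a)^*\equiv\Op(\bar a),\qquad[\Op(a),S_t[f]]\equiv0,\\
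  t\bD\Op(a)\equiv\sum_{j=1}^k\Op(\partial_ja)S_t[f^j].
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:support}
Let $w$ be as in Lemma~\ref{lem:symbol}. Let $Y$ be the set of $y\in\RR^n$ such that
\[
  \Big(\sum_ip_i^0,\ \sum_if^1(y_i)\cdot p_i,\ \dots,\ \sum_if^k(y_i)\cdot p_i\Big)\notin\supp a
\]
whenever $p_i\in\spec B_i$. Then $1_Y(x/t)W_w\Op(a)\equiv0$.
\end{lemma}

\begin{proof}
Let $w(\tau)$ have the letters $\exp(i\tau f(x_i/t)\cdot\delta)B_i$. These are translates of the $B_i$, with seminorms growing polynomially in $\tau$, and \eqref{eq:symbol} applies to them. Let $\chi\in\CcI((-1,E+2))$. Differentiating $W_{w(\tau)}e^{-i\tau A_t[f]}\chi(H)$ in $\tau$, we find
\[
  W_we^{i\tau A_t[f]}\chi(H)=W_{w(\tau)}\chi(H)+O(\ang\tau^Ct^{-1/2}).
\]
Choose $\chi$ with $\chi a=a$, apply this to each factor of $\Op(a)$, and integrate against $\hat a$. The result is the word to which the multiplier $a(\sum\delta^0_i,\sum f^1(x_i/t)\cdot\delta_i,\dots)$ has been applied. It vanishes for $x/t\in Y$.
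\end{proof}

\subsection{The characteristic set}\label{sec:char}

We now show that, as $t\to\infty$, the operators of the calculus take only the values which they have on a finite collection of free particles.

By Lorentz covariance, $\Omega^\perp\cong L^2(\RR,dp;\mathfrak h)$, where $P=p$ and $M$ acts on $\mathfrak h$. The boost generator is $\pm iH^{1/2}\partial_pH^{1/2}$, and $\cP\Omega$ lies in its domain. So if $B$ is a letter with compact spectrum, then $\beta=B^*\Omega$ is a continuous, compactly supported function of $p$. The operator $W_B^*W_B$ has the fibers $2\pi\ang{\beta(p),\cdot}\beta(p)$. We write $\Pi_\mu=1_{\{\mu\}}(M)$, $\omega_\mu(p)=\sqrt{p^2+\mu^2}$ and
\[
  \abs\beta_{\pp}=\sup_{\mu,p}\norm{\Pi_\mu\beta(p)}.
\]
Let $J^\nu=\dot q^\nu[z]$. On $\cH_{E+4}$ this operator is bounded and commutes with $P$, and $(\sigma^\nu B)^*\Omega=J^\nu\beta$.

\begin{lemma}\label{lem:virial}
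As $L\to\infty$, we have $\norm{\ang{W_B^*W_B}_L}\to2\pi\abs\beta_{\pp}^2$. If $\beta\in\cH_{E+3}$, then also
\[
  \abs{\ang{J^\nu}_L\beta-H^{-1}PP^\nu\beta}_{\pp}\to0.
\]
\end{lemma}

\begin{proof}
The operator $Y_k=q^\nu[e^{ikz}]$ adds the momentum $k$. Thus, on $\cH_{E+3}$,
\[
  \Pi_\mu\,\dot q^\nu\Big[\frac{e^{ikz}-1}{ik}\Big]\Pi_\mu=\frac{\omega_\mu(P)-\omega_\mu(P-k)}k\,\Pi_\mu Y_k\Pi_\mu.
\]
By the proof of Lemma~\ref{lem:symbol}, the norm of $\dot q^\nu[F]$ on this space is at most $C\norm{F'}_\infty$. We may therefore take strong limits as $k\to0$, and obtain
\begin{equation}\label{eq:virial}
  \Pi_\mu J^\nu\Pi_\mu=H^{-1}PP^\nu\Pi_\mu.
\end{equation}

The values of $\beta$ form a compact subset of $\mathfrak h$. Up to a uniformly small error, $\beta$ is thus the sum of finitely many components $\Pi_\mu\beta$ and a component $\beta_c$ in the continuous subspace of $M$. Note also that $\sqrt{p^2+M^2}$ is bi-Lipschitz in $M$, uniformly on bounded sets. By Wiener's theorem, $\beta_c$ contributes nothing to the first limit. The finitely many eigencomponents decouple under averaging, and this gives the first claim.

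For the second claim we use
\[
  \Pi_\mu\ang{J^\nu}_L\beta_c=\Pi_\mu J^\nu\frac1L\int_0^Le^{-is(H-\omega_\mu(P))}\beta_c\,ds,
\]
which tends to zero uniformly in $\mu$ and $p$. Next, $\Pi_\mu\beta$ is a uniform limit of vectors $\theta(M)\beta$ with $\theta$ smooth, so $J^\nu\Pi_\mu\beta$ is continuous in $p$. Hence $\ang{J^\nu}_L\Pi_\mu\beta\to\Pi_\mu J^\nu\Pi_\mu\beta$ uniformly, and we apply \eqref{eq:virial}.
\end{proof}

Let $\cM\subset[1,\infty)$ be the closure of the set of masses.

\begin{definition}
A \emph{configuration} is a finite, possibly empty, family $(y_i,p_i)$, where $y_i\in[-\infty,\infty]$, the $p_i$ are future timelike with masses in $\cM$, and $\sum p_i^0\le E+2$. We set $u_i=p_i^1/p_i^0$. The \emph{values} of $H$, $A_t[f]$ and $S_t[f]$ on the configuration are
\[
  \sum p^0_i,\qquad \sum f(y_i)\cdot p_i,\qquad s[f]=\sum(u_i-y_i)f'(y_i)\cdot p_i.
\]
The configuration is \emph{radial} if $y_i=u_i$ for all $i$.
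\end{definition}

The configurations form a compact space, and we regard symbols as functions on it through these values.

Fix a sequence $t_j\to\infty$ and a free ultrafilter. Let $\cK$ be the ultrapower of $L^2(\RR_s;\cH)$, that is, the Hilbert space of bounded sequences modulo those whose norms tend to zero along the ultrafilter. Bounded sequences of operators act on ultrapowers. Let $\cK_0$ consist of those $\xi\in\cK$ which lie in the closed span of the ranges of $\theta(H)$, $\theta\in C_c((-1,E+2))$, and which satisfy
\[
  e^{-i\tau H}\xi=\xi(\cdot+\tau)\quad\text{for all }\tau.
\]
The sequences $\gamma Q_{t_j}[f]\gamma$ define commuting self-adjoint operators $\bA[f]$ on $\cK_0$, among them $H$ and $P$. By the mean ergodic theorem, $\ang{\gamma J_{t_j}[g]\gamma}_L$ converges strongly on $\cK_0$, as $L\to\infty$, to the compression $\bJ[g]$ of $\gamma J_{t_j}[g]\gamma$. By \eqref{eq:avgcomm}, $\bJ[g]$ commutes with all $\bA[f]$.

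A bounded sequence $\psi_j\in\cH_{E'}$, $E'<E+2$, defines the element
\begin{equation}\label{eq:xi}
  \xi=\big(t_j^{-1/4}1_{[0,\sqrt{t_j}]}(s)e^{-isH}\psi_j\big)_j\in\cK_0.
\end{equation}
The sequence $\Op(a)\psi_j$ then defines $a(H,\bA)\xi$, and
\begin{equation}\label{eq:Slimit}
  \lim\ang{\psi_j,S_{t_j}[f]\psi_j}=\ang{\xi,(\bJ[f']-\bA[yf'])\xi}.
\end{equation}

\begin{proposition}\label{prop:char}
Let $\cK'\subset\cK_0$ be a closed subspace which is invariant under all $\bA[f]$ and under one operator $\bJ[g]$. For every character $\lambda$ of the unital $C^*$-algebra which they generate on $\cK'$, there is a configuration such that
\[
  \lambda(\bA[f])=\sum f(y_i)\cdot p_i\quad\text{for all }f,\qquad\lambda(\bJ[g])=\sum u_i\,g(y_i)\cdot p_i.
\]
If $W_w=0$ on $\cK'$ for all words of length at most $1$, the configuration can be chosen with at least two particles.
\end{proposition}

\begin{proof}
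By compactness it suffices to prove the identities up to $O(\epsilon)$ for $\bJ[g]$ and finitely many $\bA[f]$, including $H$. Let $\cK_\epsilon\neq0$ be the joint spectral subspace of $\cK'$ on which these operators are within $\epsilon$ of their values under $\lambda$. By the frame condition, some $W_w$ does not vanish on $\cK_\epsilon$. Let $n$ be the smallest length of such a word. If $n=0$, the empty configuration works, since all the operators annihilate $\Omega$. Assume that $n\ge1$, and let $\xi\in\cK_\epsilon$.

We first show that, for words of length $n$, only the one-particle components of the letters matter. Interchanging two adjacent letters changes $W_w\xi$, at fixed $z=x_{i+1}-x_i$, by a word of length $n-1$ containing the letter $[B_i,B_{i+1}(z)]$. This letter is continuous and rapidly decreasing in $z$, so the change is zero by minimality. The same argument with the letter $B_iB_{i+1}(z)$, $\abs z\le\rho$, now gives $W_w\xi=F_\rho W_w\xi$ for every $\rho$. Moreover, $\norm{W_we^{-i\tau H}\xi}$ does not depend on $\tau$. Set $K_i(\tau)=e^{i\tau H}W_{B_i}^*W_{B_i}e^{-i\tau H}$. Applying Lemma~\ref{lem:gram}(2) to the family of time translates of $w$ by $\tau\in[0,L]$, we obtain
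\[
  \norm{W_w\xi}^2\le n!\,\norm\xi^2\Big\lVert\frac1L\int_0^LK_1(\tau)\otimes\dots\otimes K_n(\tau)\,d\tau\Big\rVert.
\]
We bound all factors but one by their norms and use Lemma~\ref{lem:virial}. For letters with compact spectrum and for each $i$, this gives
\begin{equation}\label{eq:ppbound}
  \norm{W_w\xi}\le C_n\norm\xi\,\abs{B_i^*\Omega}_{\pp}\prod_{k\neq i}\norm{W_{B_k}}.
\end{equation}

Letters with compact spectrum are dense, and we decompose them by a partition of unity in $\delta$. By \eqref{eq:ppbound}, there is a word $w$ of length $n$ with $W_w\neq0$ on $\cK_\epsilon$, such that $\spec B_i$ lies within $\epsilon$ of a point $p_i$ with mass in $\cM$. We also choose a product $Y$ of intervals on which the profiles oscillate by at most $\epsilon$, such that $1_YW_w\neq0$ on $\cK_\epsilon$. Here $1_Y$ stands for $1_Y(x/t_j)$. Fix $y\in Y$.

Let $N$ be the supremum of the norms of $1_YW_{w'}$ on $\cK_\epsilon$, where $w'$ runs over the words obtained by translating the letters of $w$ independently in spacetime. Then $0<N<\infty$ by \eqref{eq:ppbound}. If $\theta$ is smooth, $(\theta(\delta)-\theta(p_i))B_i$ is an integral of translates of $B_i$ against a function with $L^1$ norm $O(\epsilon)$. So applying $\theta(\delta)$ to the $i$th letter multiplies $1_YW_{w'}$ by $\theta(p_i)$, with an error $O(\epsilon N)$ on $\cK_\epsilon$. By \eqref{eq:symbol},
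\[
  \Big\lvert\lambda(\bA[f])-\sum f(y_i)\cdot p_i\Big\rvert\,\norm{1_YW_{w'}\xi}\le Cn\epsilon N\norm\xi.
\]
Taking the supremum over $w'$ and $\xi$ shows that the first factor is $O(n\epsilon)$. For $\bA[f]=H$ this bounds $n$, because $p^0_i\ge1$. It also shows that $W_{w'}\gamma=W_{w'}$ for small $\epsilon$.

The same argument applies to $\bJ[g]$. Indeed, by \eqref{eq:symbol}, \eqref{eq:ppbound} and Lemma~\ref{lem:virial}, the time average of $\sigma^\nu$ acts on each letter, in the limit $L\to\infty$, as $\theta(\delta)$ with $\theta(p)=p^1p^\nu/p^0$.
\end{proof}

\begin{corollary}\label{cor:mourre}
If $s[f]<0$ on all configurations with values in $\supp b$, then there is $c>0$ such that
\[
  \Op(b)^*S_t[f]\Op(b)\le-c\Op(b)^*\Op(b)+Ct^{-1/2}.
\]
\end{corollary}

\begin{proof}
By compactness there is a symbol $b'$, equal to $1$ on $\supp b$, such that $s[f]\le-2c$ on the configurations with values in $\supp b'$. Proposition~\ref{prop:char} and \eqref{eq:Slimit}, applied to arbitrary sequences, give $\Op(b')^*(S_t[f]+2c)\Op(b')\le c$ for large $t$. Multiply by $\Op(b)^*$ and $\Op(b)$, and use \eqref{eq:calculus}.
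\end{proof}

\begin{corollary}\label{cor:thresholds}
The set $\Theta$ of finite sums of elements of $\cM$, including $0$, is closed and countable.
\end{corollary}

\begin{proof}
Let $\mu$ be a limit of distinct masses $\mu_j$, and take $E>\mu$. Choose unit vectors $\psi_j=f_j\otimes v_j$ with $Mv_j=\mu_jv_j$ and $\supp f_j\subset[-1/j,1/j]$. Since $v_j\to0$ weakly, the vector \eqref{eq:xi} lies in the common kernel $\cK'$ of the words of length at most $1$. This space is invariant by \eqref{eq:symbol}, because strict letters give a dense set of the operators $W_B$. We have $H\xi=\mu\xi$, and $\ang{\xi,\bJ[(0,1)]\xi}=0$ by \eqref{eq:virial}. The value of $\bJ[(0,1)]$ on a configuration is $\sum(p^1_i)^2/p_i^0\ge0$. Hence Proposition~\ref{prop:char} gives at least two particles, all at rest, of total energy $\mu$.

Thus each point of $\cM$ is either one of the countably many masses, or a sum of points of $\cM$ which are smaller by at least $1$. By induction, $\cM\cap[0,k]$ is countable for all $k$. Since $\cM$ is closed and contained in $[1,\infty)$, the claim follows.
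\end{proof}

\section{Localizers}\label{sec:localizers}

\subsection{Geometry of the flow}

All velocities in a configuration satisfy $\abs u\le\bar v\coloneqq(1-(E+2)^{-2})^{1/2}$. We choose a smooth concave function $\ell$ on $\RR$, with tangent line $\ell_y$ at $y$, such that
\begin{enumerate}
\item $\ell(y)=\sqrt{1-y^2}$ for $\abs y\le\bar v$,
\item $\ell''<0$ on $[-2,2]$, and $\ell''=0$ outside $[-3,3]$,
\item $\ell_y(u)>E+3$ for $\abs y\ge2$ and $\abs u\le\bar v$.
\end{enumerate}
Let $\zeta=(\ell-y\ell',\ell')$, and let $\Phi$ be the variable corresponding to $A_t[\zeta]$. On configurations,
\begin{equation}\label{eq:Phi}
  \Phi=\sum p_i^0\ell_{y_i}(u_i),\qquad s[\zeta]=\sum p_i^0\ell''(y_i)(u_i-y_i)^2\le0.
\end{equation}
All terms of $\Phi$ are positive. If $\Phi\le E+3$, then all $\abs{y_i}<2$, so $s[\zeta]=0$ only for radial configurations. For these, $\Phi$ is the sum of the masses and lies in $\Theta$.

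\subsection{Localization to the radial set}

The tensor square of the theory acts on $\tilde\cH=\cH\otimes\cH$, with Hamiltonian $\tilde H=H\otimes1+1\otimes H$. It satisfies all our assumptions, with the frame $W\otimes W$ and the densities $q^\nu\otimes1+1\otimes q^\nu$. We mark its objects with a tilde, and note that $\Theta\subset\tilde\Theta$. The results of this section hold for both theories, with the same symbols.

Fix a radial configuration $\mathbf c$ of energy at most $E$, whose distinct velocities are $v_1<\dots<v_k$ with $k\ge2$. Let $\Phi_0$ be the value of $\Phi$ on $\mathbf c$. Choose $r\in(0,1/3)$ such that the intervals $I_j=[v_j-3r,v_j+3r]$ are disjoint. We introduce four more variables.
\begin{enumerate}
\item $G_0$ has a profile equal to the constant $\zeta(v_j)$ on each $I_j$.
\item $G_1$ and $G_2$ have the profiles $(\theta,0)$ and $(1-\theta,0)$, where $\theta=1$ on $I_1$ and $\theta=0$ on the other intervals.
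\item $I$ has the profile $(\varpi,0)$, where $\varpi=\ell_{v_j}-\ell$ on $I_j$, and $\varpi>0$ on $[-\infty,\infty]\setminus\{v_1,\dots,v_k\}$.
\end{enumerate}
Choose $\epsilon\in(0,1)$ such that $\varpi>20\epsilon$ outside the $r$-neighborhood of $\{v_1,\dots,v_k\}$. On a configuration with $I\le5\epsilon$, all $y_i$ lie in this neighborhood. There $G_0-\Phi=\sum p_i^0(\varpi(y_i)+\varpi'(y_i)(u_i-y_i))$, that is,
\begin{equation}\label{eq:inertia}
  s[(\varpi,0)]=G_0-\Phi-I.
\end{equation}
On $\mathbf c$ itself, $G_0=\Phi_0$, $I=0$ and $G_1,G_2>0$.

\begin{definition}\label{def:localizer}
A symbol is \emph{separating} if it is supported in $\{I\le5\epsilon,\ G_1>0,\ G_2>0\}$. A \emph{localizer} to $\mathbf c$ is a real symbol
\[
  a=\chi(H)\,\kappa(\Phi)\,g(G_0,G_1,G_2)\,h(I),
\]
equal to $1$ near $\mathbf c$, such that
\begin{enumerate}
\item $\kappa\in\CcI((\Phi_0-\epsilon,\Phi_0+\epsilon))$ and $\supp\kappa'\cap\tilde\Theta=\varnothing$,
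\item $g\in\CcI((\Phi_0-\epsilon,\Phi_0+\epsilon)\times(0,\infty)^2)$,
\item $h=1$ on $(-\infty,3\epsilon]$ and $h=0$ on $[4\epsilon,\infty)$.
\end{enumerate}
\end{definition}

Localizers exist by Corollary~\ref{cor:thresholds}. Let $X_t(\rho)$ be the set of $x$ for which every $x_i/t$ is within $\rho$ of some $v_j$, at least one of them with $j=1$ and at least one with $j>1$.

\begin{lemma}\label{lem:gap}
Let $b$ be separating. If the letters of $w$ have compact spectrum in $\{p^0\ge1/4\}$, then $(1-1_{X_t(r)})W_w\Op(b)\equiv0$. If $f$ is the profile of $G_0$, $G_1$ or $G_2$, then $S_t[f]\Op(b)\equiv0$.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lem:support}. Since $f'=0$ on the intervals $I_j$, the first claim, \eqref{eq:symbol} and the frame condition give $(J_t[f']-Q_t[yf'])\Op(b)\equiv0$. Finally, $[e^{isH},\Op(b)]\equiv0$ for $\abs s\le\sqrt t$, so we may average in time.
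\end{proof}

In particular, for every separating symbol $a$,
\begin{equation}\label{eq:Da}
  t\bD\Op(a)\equiv\Op(\partial_\Phi a)S_t[\zeta]+\Op(\partial_Ia)S_t[(\varpi,0)].
\end{equation}

\subsection{Propagation estimates}

A real symbol $b$ is called \emph{Kato smooth} if
\[
  \int_1^\infty\norm{\Op(b)e^{-itH}\psi}^2\,\frac{dt}t\le C\norm\psi^2\quad\text{for all }\psi.
\]

\begin{proposition}\label{prop:propagation}
Let $a$ be a localizer. There are Kato smooth symbols $b_1,b_2$ with $b_1=1$ on $\supp\partial_\Phi a$ and $b_2=1$ on $\supp\partial_Ia$.
\end{proposition}

\begin{proof}
First let $b=\chi_1(H)\kappa_1(\Phi)$ with $\kappa_1\in\CcI((-\infty,E+3)\setminus\tilde\Theta)$. By \eqref{eq:Phi}, $s[\zeta]<0$ on configurations with values in $\supp b$. Set $a'=\chi_1(H)^2\int_\Phi^\infty\kappa_1^2$. Then \eqref{eq:calculus} and Corollary~\ref{cor:mourre} give
\[
  \bD\operatorname{Re}\Op(a')\ge ct^{-1}\Op(b)^*\Op(b)-Ct^{-3/2}.
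\]
Since $\Op(a')$ is bounded, integration shows that $b$ is Kato smooth. We take $b_1$ of this form.

Next let $b_2=\chi_2(H)\kappa_2(\Phi)g_2(G)h_2(I)$, where $\kappa_2$ and $g_2$ satisfy (1) and (2) of Definition~\ref{def:localizer} and $h_2\in\CcI((2\epsilon,5\epsilon))$. The factors can be chosen so that $b_2=1$ on $\supp\partial_Ia$. By \eqref{eq:inertia}, $s[(\varpi,0)]<0$ on configurations with values in $\supp b_2$. We apply \eqref{eq:Da} to $a''=(\chi_2\kappa_2g_2)^2\int_I^\infty h_2^2$. Choose $b$ as in the first part with $b=1$ on $\supp\partial_\Phi a''$. Then
\[
  \bD\operatorname{Re}\Op(a'')\ge ct^{-1}\Op(b_2)^*\Op(b_2)-Ct^{-1}\Op(b)^*\Op(b)-Ct^{-3/2},
\]
and so $b_2$ is Kato smooth.
\end{proof}

\section{Construction of the wave operators}\label{sec:construction}

In this section we prove the following theorem.

\begin{theorem}\label{thm:complete}
Consider a massive Wightman theory of finitely many Hermitian scalar fields on $\RR^{1+1}$, which satisfies linear energy bounds and the frame condition. Then the wave operators $V^\pm\colon\cF\to\cH$ exist and are unitary.
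\end{theorem}

The hypotheses are invariant under time reflection, so we only treat $V^+$.

\subsection{Splitting a state}\label{sec:splitting}

Let $a$ be a localizer to $\mathbf c$, and set $v_*=(v_1+v_2)/2$. Take $W$ and $R$ from Lemma~\ref{lem:dual} for the energy $E+3$. For $x\in X_t(2r)$, let $e(x')$ and $e(x'')$ be the vectors of the subwords located to the left and to the right of $tv_*$. We define
\[
  U_t\psi=\gamma(\tilde H)\int_{X_t(2r)}(RW\psi)(x)\,e(x')\otimes e(x'')\,dx.
\]
By Lemma~\ref{lem:gram}, $U_t\colon\cH\to\Omega^\perp\otimes\Omega^\perp$ is uniformly bounded.

\begin{lemma}\label{lem:split}
There is $c>0$ such that, for every separating symbol $b$, every symbol $b'$, and $\abs s\le ct$,
\begin{align}
  \Op(b)^*U_t^*U_t\Op(b)&\equiv\Op(b)^*\Op(b),\label{eq:U1}\\
  U_{t+s}e^{-isH}\Op(b)&\equiv e^{-is\tilde H}U_t\Op(b)\equiv U_te^{-isH}\Op(b),\label{eq:U2}\\
  U_t\Op(b')\Op(b)&\equiv\widetilde{\Op}(b')U_t\Op(b).\label{eq:U3}
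\end{align}
\end{lemma}

\begin{proof}
We say that a bounded family $\Xi_t\in\cH$ \emph{splits as} $\tilde\Xi_t\in\tilde\cH$ if
\[
  \Xi_t\equiv\int AA'\Omega\,dm_t(A,A'),\qquad\tilde\Xi_t\equiv\int A\Omega\otimes A'\Omega\,dm_t(A,A').
\]
Here $A,A'$ are as in Lemma~\ref{lem:cluster}, with $x_0=tv_*$ and $\rho$ a fixed multiple of $t$, and $m_t$ is a complex measure with polynomially bounded total variation. By locality and Lemma~\ref{lem:cluster}, splitting preserves inner products up to $O(t^{-1/2})$. For the integrals themselves the error is $O(t^{-\infty})$, so $\Xi_t$ determines $\tilde\Xi_t$ up to $O(t^{-1/2})$.

Let $\psi=\Op(b)\varphi$ with $\norm\varphi\le1$. By Lemma~\ref{lem:gap} and the locality of $R$, the function $RW\psi$ is supported in $X_t(3r/2)$ up to $O(t^{-1/2})$. Since $\psi=\gamma W^*RW\psi$, Lemma~\ref{lem:gram}(1) shows that $RWe^{-isH}\psi$ is supported in $X_t(2r)\cap X_{t+s}(2r)$ up to the same error, if $c$ is small. The operator $\gamma$ is an integral of time translations with a rapidly decreasing weight. Hence
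\[
  e^{-isH}\psi=\gamma W^*RWe^{-isH}\psi=e^{-isH}\gamma W^*RW\psi
\]
splits as each of $U_{t+s}e^{-isH}\psi$, $U_te^{-isH}\psi$ and $e^{-is\tilde H}U_t\psi$. This proves \eqref{eq:U1} and \eqref{eq:U2}.

Next, $Q_t[f]$ acts on $AA'\Omega$ by commutation with one factor at a time. The new factors form a bounded set once we absorb into them the weight coming from $\gamma$. So $A_t[f]\psi$ splits as $\tilde A_t[f]U_t\psi$. It also splits as $U_tA_t[f]\psi$, because $A_t[f]\psi\equiv\Op(b)A_t[f]\varphi$. Thus $U_tA_t[f]\Op(b)\equiv\tilde A_t[f]U_t\Op(b)$, and Duhamel's formula gives \eqref{eq:U3}.
\end{proof}

\begin{proposition}\label{prop:DS}
The operators $\Gamma_t=e^{it\tilde H}U_t\Op(a)e^{-itH}$ and their adjoints converge strongly as $t\to\infty$. The limit $\Gamma$ intertwines $H$ and $\tilde H$, has range in $\Omega^\perp\otimes\Omega^\perp$, and satisfies $\norm{\Gamma\psi}=\lim\norm{\Op(a)e^{-itH}\psi}$.
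\end{proposition}

\begin{proof}
We first make $U_t$ differentiable. Let $\rho\in\CcI((-c,c))$ have integral $1$, and define $U_t'$ by
\[
  e^{it\tilde H}U_t'e^{-itH}=\int t^{-1}\rho(t'/t-1)\,e^{it'\tilde H}U_{t'}e^{-it'H}\,dt'.
\]
The $t$-derivative of the weight has integral zero and $L^1$ norm $O(t^{-1})$. So \eqref{eq:U2} gives $U_t'\Op(b)\equiv U_t\Op(b)$ for separating $b$, and shows that the Heisenberg derivative of $U'_t$ is $O(t^{-3/2})$ after composition with $\Op(a)$.

Define $\Gamma_t'$ with $U_t'$ in place of $U_t$, so that $\Gamma'_t\equiv\Gamma_t$. In \eqref{eq:Da} we write $\partial_\Phi a=b_1(\partial_\Phi a)b_1$ and $\partial_Ia=b_2(\partial_Ia)b_2$. By \eqref{eq:calculus} and \eqref{eq:U3},
\[
  \partial_t\Gamma'_t=\frac1t\sum_{j=1}^2e^{it\tilde H}\,\widetilde{\Op}(b_j)^*\,Y_{j,t}\Op(b_j)\,e^{-itH}+O(t^{-3/2}),
\]
with $Y_{j,t}$ uniformly bounded. By Proposition~\ref{prop:propagation}, the $b_j$ are Kato smooth for both theories. The Cauchy--Schwarz inequality then gives the strong convergence of $\Gamma_t'$ and of its adjoint. The remaining claims follow from \eqref{eq:U1} and \eqref{eq:U2}.
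\end{proof}

\subsection{Scattering states}\label{sec:HR}

An \emph{elementary tensor} is a symmetric product $\varphi=\psi_1\vee\dots\vee\psi_n\in\cF$ with $\psi_i=f_i(P)\Pi_{\mu_i}B_i^*\Omega$, where the $B_i$ are strict letters, $f_i\in\CcI(\RR)$, and the velocity sets $\omega_{\mu_i}'(\supp f_i)$ are disjoint. Products are normalized so that their inner products are permanents. Elementary tensors span a dense subspace, since coinciding velocities form a null set.

Let $\Psi^\eta_t$ be the vector \eqref{eq:HR} with $B_i$ replaced by
\[
  B_i^\eta=\theta\big(\eta^{-1}((\delta^0)^2-(\delta^1)^2-\mu_i^2)\big)B_i,\qquad\theta\in\CcI(\RR;\RR),\quad\theta(0)=1.
\]
For $n=1$ we have $\Psi_t^\eta\to e^{-itH}\psi_1$ as $\eta\to0$, uniformly in $t$. For general $n$, the functions $f_{i,t}$ are concentrated where $x/t$ lies in the velocity sets. So Lemma~\ref{lem:gram}(2) expresses the inner products of such vectors as permanents, up to $o(1)$ as $t\to\infty$.

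Consider the Banach space of bounded families $(\Psi_t)_{t\ge1}$ modulo those tending to zero, with the norm $\limsup_{t\to\infty}\norm{\Psi_t}$. By the above, $\Psi^\eta$ converges in this space as $\eta\to0$. We denote the limit by $(\iota_t\varphi)_t$. The map $\iota$ extends to a linear isometry on $\cF$. The wave operator is defined by
\[
  V^+\varphi=\lim_{t\to\infty}e^{itH}\iota_t\varphi
\]
whenever the limit exists. For isolated masses, the limit in $\eta$ is attained at small $\eta>0$, and this is the usual definition.

For smooth $f$ which is constant near $\pm\infty$, multiplication of $f_{i,t}$ by $f(x/t)$ agrees in $L^2$, up to $o(1)$, with multiplication of $f_i$ by $f(\omega_{\mu_i}')$. Together with the adjoint of \eqref{eq:symbol}, this gives
\begin{equation}\label{eq:aplus}
  \Op(a)^*\iota_t\varphi=\iota_t(a^+\varphi)+o(1)
\end{equation}
for real symbols $a$. Here $a^+$ multiplies by the value of $a$ on the radial configuration with the given momenta, and by zero if the energy exceeds $E+2$.

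Now let $a$ be a localizer, and let $\varphi_1,\varphi_2$ be elementary tensors whose velocity sets lie to the left and to the right of $v_*$, respectively. The vector $\Psi^\eta_t$ of $\varphi_1\vee\varphi_2$ splits as the tensor product of those of $\varphi_1$ and $\varphi_2$. Since splitting preserves inner products, \eqref{eq:aplus} yields
\begin{equation}\label{eq:glue}
  \Op(a)^*U_t^*(\iota_t\varphi_1\otimes\iota_t\varphi_2)=\iota_t\big(a^+(\varphi_1\vee\varphi_2)\big)+o(1).
\end{equation}
If instead one of the velocity sets lies on the wrong side of $v_*$, the left side is $o(1)$ by Lemma~\ref{lem:gram}(1).

\begin{proof}[Proof of existence]
We use induction on the number $n$ of particles; the cases $n\le1$ are clear. Let $\varphi$ be an elementary tensor with $n\ge2$, and let $E$ exceed its energy. Each point in the support of $f_1\otimes\dots\otimes f_n$ determines a radial configuration with $n$ distinct velocities, and hence a localizer $a$. By a partition of unity we may assume that $a^+\varphi=\varphi$, and that $\varphi=\varphi_1\vee\varphi_2$ as in \eqref{eq:glue}, where $\varphi_1$ is the leftmost particle. Then
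\[
  e^{itH}\iota_t\varphi=\Gamma_t^*\big(e^{itH}\iota_t\varphi_1\otimes e^{itH}\iota_t\varphi_2\big)+o(1).
\]
The right side converges by Proposition~\ref{prop:DS} and the induction hypothesis. Thus $V^+$ exists on all of $\cF$. It is an isometry and intertwines the free energy with $H$.
\end{proof}

\begin{proof}[Proof of completeness]
Let $\cH^+=\Ran V^+$. This closed subspace reduces $H$, and it contains $\Omega$ and the one-particle space. By \eqref{eq:glue} and the sentence following it, the operator $\Gamma$ of every localizer satisfies
\begin{equation}\label{eq:range}
  \Gamma^*(\cH^+\otimes\cH^+)\subset\cH^+.
\end{equation}

We prove that $\cH_E\subset\cH^+$ by induction on the integer $E$, starting from $\cH_0=\CC\Omega$. Suppose that $\psi\in\cH_E$ is a unit vector orthogonal to $\cH^+$, and write $\psi(t)=e^{-itH}\psi$. The function $\ang{\psi(t),A_t[\zeta]\psi(t)}$ is bounded, so there is a sequence $t_j\to\infty$ with
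\[
  \liminf\ang{\psi(t_j),S_{t_j}[\zeta]\psi(t_j)}\ge0.
\]
Let $\xi$ be given by \eqref{eq:xi} with $\psi_j=\psi(t_j)$. Consider its spectral measure for the operators $\bA[f]$ and $\bJ[\zeta']$. By Proposition~\ref{prop:char}, each point of the support is given by a configuration. By \eqref{eq:Slimit} and \eqref{eq:Phi}, these configurations satisfy $s[\zeta]=0$.

If $f$ vanishes near $[-1,1]$, then $Q_t[f]\psi(t)\to0$. This follows from locality for vectors in $\cP\Omega\cap\cH_E$, and in general by density. Hence the configurations in the support have all $\abs{y_i}\le1$, and so they are radial. The distribution of $(H,P)$ in $\xi$ is the same as in $\psi$, and $\psi$ lies in the continuous subspace of $M$. Since $\Theta$ is countable, one of these configurations, $\mathbf c$, has invariant mass outside $\Theta$. Its particles cannot all have the same velocity.

Let $a$ be a localizer to $\mathbf c$. By Proposition~\ref{prop:DS}, $\norm{\Gamma\psi}=\norm{a(H,\bA)\xi}>0$. On the other hand, $\Gamma\psi$ lies in $\Omega^\perp\otimes\Omega^\perp$ and has energy at most $E$. Therefore
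\[
  \Gamma\psi\in\cH_{E-1}\otimes\cH_{E-1}\subset\cH^+\otimes\cH^+.
\]
By \eqref{eq:range}, $\norm{\Gamma\psi}^2=\ang{\Gamma^*\Gamma\psi,\psi}=0$, which is a contradiction.
\end{proof}

\section{The case of \texorpdfstring{$\phi^4_2$}{the quartic interaction}}\label{sec:phi4}

The $\phi^4_2$ theory satisfies the Wightman axioms, except possibly for uniqueness of the vacuum, and the $\phi$-bounds, which give linear energy bounds \cite{GRS,Simon,GJ}. Theorem~\ref{thm:main} therefore follows from Theorem~\ref{thm:complete} and the next result.

\begin{theorem}\label{thm:frame}
If the $\phi^4_2$ theory is massive, it satisfies the frame condition.
\end{theorem}

From now on $z=(t,x)$ is a Euclidean point, and we retain only the notation of Section~\ref{sec:wave}. We first show that a state of bounded energy is detected by finitely many of its joint cumulants with the Euclidean field. We then express these cumulants through words.

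\subsection{The lattice approximation}\label{sec:inputs}

Let $\Lambda=[-T,T]\times[-L,L]$, with $T,L$ large integers. We use the following facts \cite{GRS,GRS2,Simon}.

The half-Dirichlet Schwinger functions in $\Lambda$ increase to those of the infinite volume theory, which are locally square integrable. As $T\to\infty$ at fixed $L$, they converge to those of a stationary, reflection symmetric Markov process. By the mass gap, the infinite volume two-point function $S$ decays exponentially.

Let $\nu$ be the lattice measure in $\Lambda$ with spacing $\epsilon$, $\epsilon^{-1}\in\mathbb N$. Inner products, gradients and kernels on the lattice refer to the weight $\epsilon^2$ per site. The moments of $\nu$ converge weakly to the Schwinger functions in $\Lambda$ as $\epsilon\to0$, and the densities of $\nu$ with respect to the Gaussian measures are bounded in $L^2$.

The convergence of the moments is in fact strong in $L^2(\Lambda^n)$. Indeed, let $C_0$ be the Gaussian covariance. By Wick's formula, the moments are sums of products of $C_0$ and terms $(C_0^{1/2})^{\otimes k}g_k$ with $g_k$ bounded in $L^2$, and such families are precompact. In particular, for small $\epsilon$ the covariance of $\nu$ has operator norm at most $K\coloneqq\norm S_{L^1}+1$.

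A \emph{tilt} of $\nu$ is a probability measure proportional to $e^{(y,\phi)-(\phi,m\phi)/2}\nu$, where $y$ and $m\ge0$ are functions on the sites. Let $C^{m,y}$ be its covariance. If $m\ge r$ for a constant $r\ge 0$, then pointwise
\begin{equation}\label{eq:DSS}
  0\le C^{m,y}\le C^{m,0}\le C^{r,0}.
\end{equation}
These are the FKG inequality, the inequality of Ding--Song--Sun \cite{DSS}, and Griffiths' inequality. The second extends from Ising to $\phi^4$ spins by the Griffiths--Simon approximation \cite[Sect.~2]{BD}. Thus the covariance of every tilt has norm at most $K$.

Finally, let $G_r=(-\Delta+r)^{-1}$ on $\epsilon\mathbb Z^2$. By \cite[Sect.~3]{BD}, there are $r_0\ge1$ and $f\in L^1([r_0,\infty))$, independent of $\epsilon$, such that
\begin{equation}\label{eq:BD}
  C^{r,0}\le G_r+E_r,\qquad\norm{E_r}_{L^1}\le f(r),\qquad r\ge r_0,
\end{equation}
with nonnegative convolution kernels $E_r$. The estimate in \cite{BD} is for tori, uniformly in their size, and it passes to $\Lambda$ by Griffiths' inequality. All constants below are independent of $\Lambda$ and of the sufficiently small spacing $\epsilon$.

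\subsection{Stochastic localization}

For a function $F$ and a given tilt, let
\[
  \kappa_n(F)=\nabla_h^n\big|_{h=0}\,\frac{\EE Fe^{(h,\phi)}}{\EE e^{(h,\phi)}}.
\]
This is the joint cumulant of $F,\phi(z_1),\dots,\phi(z_n)$. We denote the cumulants of $\phi$ alone by $c_n$.

Let $O$ be a set of sites. To \emph{observe} $O$ means to condition on $y_r=1_O(r\phi+\beta_r)$, where $\beta$ is an independent Brownian motion. The conditional measure at time $r$ is again a tilt, with $m$ increased by $r1_O$. Write $\EE_r$ for its expectation, and $\kappa_n(r)$ for the cumulants of $F$ with respect to it. As a function of $(r,y)$, $\EE_rF$ is annihilated by $\partial_r+\frac12\Delta_y+(\EE_r\phi,1_O\nabla_y)$. Differentiating this equation and using It\^o's formula gives
\begin{equation}\label{eq:ito}
  d\kappa_n=\kappa_{n+1}\cdot1_O\,d\tilde\beta_r-\sum_{\varnothing\neq I\subset\{1,\dots,n\}}c_{\abs I+1}(z_I,\cdot)\cdot1_O\,\kappa_{n-\abs I+1}(\cdot,z_{I^c})\,dr,
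\end{equation}
where $\tilde\beta$ is a Brownian motion and $\kappa_0=\EE_rF$. In particular, $\partial_r\Var(\EE_rF)=\EE\norm{1_O\kappa_1}^2$, and the drift of $\kappa_1$ is $-c_21_O\kappa_1$.

\begin{lemma}\label{lem:poincare}
For every tilt,
\begin{equation}\label{eq:PI}
  \Var F\le C\,\EE\,(\abs{\nabla F},G_{r_0}\abs{\nabla F}),
\end{equation}
where $\abs{\nabla F}$ is taken site by site. Moreover, let $O=\{-3\le t\le0\}$, and let $F$ depend only on the sites with $-5/2\le t\le-1/2$. Then
\begin{equation}\label{eq:PIslab}
  \EE\Var(F\mid y_s)\le\eta(s)\,\EE\norm{\nabla F}^2,\qquad\text{with }\eta(s)\to0\text{ as }s\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $F$ smooth with compact support. First observe all sites. Then $\Var F=\int_0^\infty\EE\norm{\kappa_1(r)}^2\,dr$. By \eqref{eq:ito},
\[
  \kappa_1(r)=\EE_r[N(r,r')\kappa_1(r')],\qquad\partial_{r'}N=Nc_2(r'),\quad N(r,r)=1.
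\]
For $r\ge r_0$, \eqref{eq:DSS} and \eqref{eq:BD} give $0\le N(r,r')\le\exp\int_r^{r'}(G_\rho+E_\rho)\,d\rho$ pointwise. Integration by parts in the conditional measure shows that $r'\kappa_1(r')\to\nabla F$ in $L^1$ as $r'\to\infty$. Hence
\begin{equation}\label{eq:gradient}
  \abs{\kappa_1(r)}\le K_r\,\EE_r\abs{\nabla F},\qquad K_r=G_r\exp\int_r^\infty E_\rho\,d\rho.
\end{equation}
For $r\le r_0$ we use $\norm{N(r,r_0)}\le e^{Kr_0}$. Since $\int_{r_0}^\infty G_r^2\,dr=G_{r_0}$, we obtain \eqref{eq:PI}.

For \eqref{eq:PIslab}, let $s\ge r_0$ and start from the conditional measure given $y_s$. We observe $O^c$ for a time $s$, after which $m=s$ everywhere, and then we observe all sites. By \eqref{eq:gradient}, the last stage contributes at most $Cs^{-1}\EE\norm{\nabla F}^2$ to the variance. While $O^c$ is observed, $1_{O^c}\kappa_1$ has the drift $-1_{O^c}c_21_{O^c}\kappa_1$, and $\norm{c_2(r)}\le r^{-1}+f(r)$ for $r\ge r_0$. Therefore
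\[
  \int_0^s\EE\norm{1_{O^c}\kappa_1(r)}^2\,dr\le C\int_0^s\frac{s^2\,dr}{(1+r)^2}\;\EE\norm{1_{O^c}\kappa_1(s)}^2.
\]
By \eqref{eq:gradient}, the right side is at most $C(s\norm{1_{\abs t\ge1/2}K_s}_{L^1})^2\,\EE\norm{\nabla F}^2$. Now $sG_s$ is a probability density with $\int t^2sG_s=2/s$, and $s\norm{K_s-G_s}_{L^1}\le\exp(\int_s^\infty f)-1$. So the prefactor tends to zero.
\end{proof}

\begin{lemma}\label{lem:bessel}
For every tilt and every $n\ge1$,
\[
  \norm{\kappa_n(F)}^2_{L^2(dz)}+\sup_{t_1,\dots,t_n}\norm{\kappa_n(F)}^2_{L^2(dx)}\le C_n\Var F.
\]
\end{lemma}

\begin{proof}
Let $A_n(u)$ be the pairing of $u(z_1,\dots,z_n)$ with $\nabla^n_h(e^{(h,\phi)}/\EE e^{(h,\phi)})$ at $h=0$. Then $(u,\kappa_n(F))=\Cov(F,A_n(u))$ and $\EE A_n(u)=0$. Moreover,
\[
  \nabla_zA_n(u)=\sum_iA_{n-1}(u|_{z_i=z}).
\]
By \eqref{eq:PI} and induction, $\EE A_n(u)^2\le C_n\norm u^2$. The same induction applies if $u$ is a delta function in each time variable, because $(g\delta_t,G_{r_0}g\delta_t)\le C\norm g^2_{L^2(dx)}$.
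\end{proof}

\subsection{A lower bound for the cumulants}

Let $O=\{-3\le t\le0\}$, and let $F$ be a real polynomial in the field at positive times. For $t\le0$, let $g_t$ be the conditional expectation of $F-\EE F$, with respect to $\nu$, given the field at times at most $t$. By the Markov property, $g_t$ depends only on the field at time $t$.

\begin{proposition}\label{prop:lattice}
For every $\delta>0$ there are $n_0$ and $C$, independent of $F$, such that
\[
  \Var g_{-2}\le\delta\Var g_0+C\sum_{n=1}^{n_0}\norm{\kappa_n(F)}^2_{L^2(O^n)}.
\]
\end{proposition}

\begin{proof}
We normalize $\Var g_0=1$. Since $\Var g_{-2}\le1$, we may assume that $\Var g_{-2}\ge\delta$, and we have to bound the sum from below. Observe $O$, let $\kappa_n(r)$ be the cumulants of $g_0$, and set
\[
  v(r)=\Var(\EE_rg_0),\qquad v_n(r)=\EE\norm{\kappa_n(r)}^2_{L^2(O^n)}.
\]
Then $v'=v_1$, and $v_n(0)=\norm{\kappa_n(F)}_{L^2(O^n)}^2$. By Lemma~\ref{lem:bessel}, $v_n\le C_n$.

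\emph{Step 1: $v(s)\ge\delta^2/4$ for some $s$ depending only on $\delta$.} For lattice times $t\in[-2,-1)$, let $\tilde g_t$ be the conditional expectation of $g_t$ given the field at all times other than $t$, and let $V_t$ be the conditional variance. The conditional measure on the slice is log-concave, with Hessian at least $2\epsilon^{-2}-C\log\epsilon^{-1}\ge\epsilon^{-2}$. Its covariance is therefore at most $\epsilon^2$. It depends on the other sites only through the external field $\epsilon^{-2}(\phi_{t-\epsilon}+\phi_{t+\epsilon})$. Hence
\[
  \norm{\nabla\tilde g_t}^2\le2\epsilon^{-2}V_t,\qquad\EE V_t\le\EE(g_t-g_{t-\epsilon})^2.
\]
Let $F'=\epsilon\sum_t\tilde g_t$. At each site at most two of the gradients are nonzero, and $g_t$ is a martingale. Thus $\EE\norm{\nabla F'}^2\le4$. Also $\Var F'\le1$, and $\Cov(\tilde g_t,g_0)=\Var g_t\ge\delta$. Conditioning on $y_s$ and using \eqref{eq:PIslab}, we find
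\[
  \delta\le\Cov(F',g_0)\le2\eta(s)^{1/2}+v(s)^{1/2}.
\]
We fix $s\ge1$ with $2\eta(s)^{1/2}\le\delta/2$.

\emph{Step 2: $v$ vanishes at most to finite order at $0$.} The law of $y_r$ has a density $e^{-U}$ with $\nabla^2U=r^{-1}-1_Oc_21_O\le r^{-1}$. Let $\mathcal L=\Delta-\nabla U\cdot\nabla$, and regard $G=\EE_rg_0$ as a function of $y_r$. Integration by parts and Bochner's formula give
\[
  v_1^2=(\EE\,G\mathcal LG)^2\le v\,\EE(\mathcal LG)^2\le v\,(v_2+v_1/r).
\]
By \eqref{eq:ito}, $v_1'\ge v_2-2Kv_1$. Thus $\mathcal N=rv_1/v$ satisfies $\mathcal N'\ge-2K\mathcal N$. By Step 1, $\mathcal N(s)$ is bounded in terms of $\delta$, so $\mathcal N\le n_0$ on $(0,s]$ for some integer $n_0=n_0(\delta)$. Integration gives
\begin{equation}\label{eq:lower}
  v(r)\ge c\,r^{n_0},\qquad0<r\le1.
\end{equation}

\emph{Step 3: Taylor expansion.} Lemma~\ref{lem:bessel}, applied to linear functions, bounds $c_{k+1}$ as an operator from $L^2(O)$ to $L^2(O^k)$. So \eqref{eq:ito} gives
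\[
  v_n'\le v_{n+1}+C_n(v_1+\dots+v_n).
\]
We use these inequalities for $n\le n_0$, together with $v_{n_0+1}\le C$. The system has nonnegative coefficients and raises the index by at most one. By comparison with the corresponding linear equations,
\[
  v(r)\le C\sum_{n=1}^{n_0}v_n(0)+Cr^{n_0+1},\qquad 0<r\le1.
\]
Together with \eqref{eq:lower} for a small fixed $r$, this bounds the sum from below.
\end{proof}

\subsection{Verification of the frame condition}

Let $F$ be a real polynomial in fields smeared with test functions in $\CcI(\{t>0\})$. Let $\psi\in\Omega^\perp$ be the vector associated with $F-\EE F$ by the Osterwalder--Schrader construction. In Proposition~\ref{prop:lattice} we let $\epsilon\to0$, then $T\to\infty$, and then $L\to\infty$.

By the Markov property and symmetry, $\Var g_0$ is the covariance of $F$ with its reflection in $t=0$, and so it tends to $\norm\psi^2$. Next, $\Var g_{-2}\ge\Cov(F,G)^2/\Var G$ for every polynomial $G$ supported in $\{t<-2\}$. After the first two limits, the supremum over $G$ is the corresponding quantity for the stationary Markov process. This is the covariance of $F$ with its reflection in $t=-2$, which tends to $\norm{e^{-2H}\psi}^2$.

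The cumulants converge in $L^2(O^n)$. For $\epsilon\to0$ this follows from Section~\ref{sec:inputs}. For the other two limits we use dominated convergence. If $R=\max\abs{x_i}$ is large, we can divide $F,\phi(z_1),\dots,\phi(z_n)$ into two groups at spatial distance at least $R/(2n)$. The cumulant is a finite sum of products of moments, in each of which one factor is a covariance between monomials from the two groups. By the Gaussian inequality \cite{Newman}, moments are bounded by sums over pairings of products of $S$. By Lebowitz's inequalities \cite[Sect.~4.3]{GJ}, such a covariance is bounded by a multiple of the sum over those pairings which link the two groups. Hence $\abs{\kappa_n(F)}$ is bounded, uniformly in $\Lambda$, by $Ce^{-cR}$ times a sum of products of factors $1+S(z_i-z_j)$ over disjoint pairs. This function is in $L^2(O^n)$.

In the limit, Lemma~\ref{lem:bessel} shows that $\kappa_n(F)|_{O^n}$ depends only on $\psi$, and we denote it by $\kappa_n(\psi)$. By density, and by taking real and imaginary parts, we obtain for all $\psi\in\Omega^\perp$
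\begin{gather}
  \norm{\kappa_n(\psi)}_{L^2(dx)}\le C_n\norm\psi\quad\text{for almost all }(t_1,\dots,t_n)\in[-3,0]^n,\label{eq:final1}\\
  \norm{e^{-2H}\psi}^2\le\delta\norm\psi^2+C_\delta\sum_{n=1}^{n_0(\delta)}\norm{\kappa_n(\psi)}^2_{L^2(O^n)}.\label{eq:final2}
\end{gather}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
Suppose that the frame condition fails at the energy $E$. The operators $W_w$ of strict words of a given length form a norm separable set. Hence there are unit vectors $\psi_j\in\cH_E$ with $W_w\psi_j\to0$ for every strict word, and we may assume that $\psi_j\perp\Omega$.

For $\psi\in\cH_E\cap\Omega^\perp$ and $A_1,\dots,A_n\in\cP$, define ordered cumulants $\tau$ recursively by
\[
  \ang{\Omega,A_1\cdots A_n\psi}=\sum_{\varnothing\neq I\subset\{1,\dots,n\}}\tau\big((A_i)_{i\in I};\psi\big)\,\Big\langle\Omega,\prod_{i\notin I}A_i\,\Omega\Big\rangle,
\]
with all indices in increasing order. The following properties are obtained from the recursion by induction on $n$.
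\begin{enumerate}
\item $\tau(\dots,A,B,\dots;\psi)-\tau(\dots,B,A,\dots;\psi)=\tau(\dots,[A,B],\dots;\psi)$.
\item If $A_1^*\Omega\in\CC\Omega$, then $\tau(A_1,\dots,A_n;\psi)=0$.
\item If all $A_i$ are letters, then $\tau(A_1,\dots,A_n;\psi)=\ang{\Omega,A_1\cdots A_n\psi}$.
\end{enumerate}

We claim that $\tau(A_1(x_1),\dots,A_n(x_n);\psi_j)$ is bounded in $L^2(dx)$, uniformly for $A_i$ in a bounded set, and that it tends to zero as $j\to\infty$. Write $A_i=B_i+A_i'$ with $B_i=\theta(\delta^0)A_i$, where $\theta$ is smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Then $B_i$ is a letter and $A_i'^*\Omega\in\CC\Omega$. On $\cH_E$, the word $(B_1,\dots,B_n)$ acts as a strict word, so the term containing only the $B_i$ satisfies the claim by (3). In any other term, we move one $A'_i$ to the first position and use (2). By (1), each interchange produces a cumulant of length $n-1$ with an entry $[A,B(z)]$, where $z$ is a difference of two positions. This entry decays rapidly in $z$. The claim follows by induction on $n$ and dominated convergence.

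Now fix $t_1<\dots<t_n<t_{n+1}=0$. Consider the distribution $\tau(\phi(\cdot),\dots,\phi(\cdot);\psi)$ on Minkowski space, and let $p_i$ be the energy-momentum removed by the $i$th field. This distribution is a finite sum of products of ordered moments. By the spectrum condition, its Fourier transform is supported where all $q_k=p_1+\dots+p_k$ lie in the closed forward cone. The Euclidean cumulant $\kappa_n(\psi)$ at the times $t_i$ is obtained by applying the Fourier multiplier
\[
  \exp\Big(-\sum_{k=1}^n(t_{k+1}-t_k)q_k^0\Big)
\]
and restricting to time zero. On the support, this multiplier agrees with a Schwartz function. Every Schwartz function is a series of tensor products from a bounded set, with summable coefficients. The claim therefore gives $\norm{\kappa_n(\psi_j)}_{L^2(dx)}\to0$ for all distinct negative times.

By \eqref{eq:final1} and dominated convergence, $\kappa_n(\psi_j)\to0$ in $L^2(O^n)$ for every $n$. Then \eqref{eq:final2} gives $e^{-4E}\le\delta$ for every $\delta>0$, which is a contradiction.
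\end{proof}

\end{document}
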